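\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\hil}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\Hf}{H_{\rm f}}
\newcommand{\Pf}{P_{\rm f}}
\newcommand{\Hw}{H^{\rm w}}
\newcommand{\br}{b^{\rm r}}
\newcommand{\ba}{b^{\rm a}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

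\begin{document}

\title{Infraparticle states in the massless Nelson model\\ for all infrared exponents, couplings and momenta}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct infraparticle states in the massless Nelson model with a form factor of order $|k|^{-1/2-\mu}$ at small $k$, for every $0\le\mu<1/2$. These are all the exponents for which the model is infrared singular and bounded below. The coupling constant is arbitrary, and the construction gives an isometry defined on all electron wave functions in $L^2(\R^3)$. For $\mu>0$ the photon cloud exerts a long-range force on the electron, so the cloud and the trajectory have to be found together. For $\mu=0$ we show that the approximating sequence of Beaud, Dybalski and Graf converges faster than any inverse power of time, at every coupling, and that its limit has the same norm as the wave function.
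\end{abstract}

\section{Introduction}

An electron coupled to massless bosons (`photons') by an infrared singular interaction travels with infinitely many soft photons. Its scattering states therefore cannot be assembled from eigenvectors of the fiber Hamiltonians. In the massless Nelson model the construction of such \emph{infraparticle states} was initiated by Fr\"ohlich \cite{Fr73,Fr74} and carried out by Pizzo \cite{Pi03,Pi05}. Beaud, Dybalski and Graf \cite{BDG} then found an approximating sequence given by a closed formula, and proved its convergence using the spectral results of \cite{AH12,DP2,DP3}. Both constructions are restricted to weak coupling, to small momenta and to form factors of order $|k|^{-1/2}$. For arbitrary coupling and general form factors, Hasler, Hinrichs and Siebert \cite{HHS} obtained dressed ground states for almost all momenta $|p|<1$. They left open the uniqueness of these states and their continuity in $p$. In this paper we construct infraparticle states without any of the three restrictions.

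Let $\F$ be the symmetric Fock space over $L^2(\R^3_k)$, with vacuum $\Omega$, and let $\hil=L^2(\R^3_x;\F)$. We write $\om=|k|$, $\Hf=\dG(\om)$, $\Pf=\dG(k)$, $N=\dG(1)$, $\vp(g)=a^*(g)+a(g)$ and $W(g)=e^{a^*(g)-a(g)}$. The Hamiltonian and its fibers are
\begin{equation}
H=\tfrac12(-i\nabla_x)^2+\Hf+\vp(ve^{-ik\cdot x}),\qquad H_p=\tfrac12(p-\Pf)^2+\Hf+\vp(v),
\end{equation}
and $E_p$ is the bottom of the spectrum of $H_p$. The form factor is
\begin{equation}
v(k)=\lambda\,\frac{\chi(k)}{\sqrt{2|k|}}\,|k|^{-\mu},\qquad \lambda\in\R\setminus\{0\},\quad 0\le\mu<\tfrac12,\qquad \nu:=1-2\mu .
\end{equation}
Here $\chi$ is smooth, real, radial, supported in the unit ball and equal to one near zero. The model of \cite{BDG} is $\mu=0$. The range of $\mu$ is the largest meaningful one. For $\mu<0$ we have $v/\om\in L^2$, which is the infrared regular case. For $\mu\ge1/2$ the energy is unbounded below, since in the vector $W(-\one_{\om\ge\si}v/\om)\Omega$ the expectation of $H_p$ is at most $\frac12p^2-\frac12\int_{\om\ge\si}v^2/\om$.

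For a velocity $|Q|<1$ put $\om_Q=\om-k\cdot Q$, $f_Q=v/\om_Q$ and $m(Q)=\int kf_Q^2\,d^3k$. We use $\ip\cdot\cdot$ for any absolutely convergent pairing. The substitution $a^{(*)}(k)\mapsto a^{(*)}(k)-f_Q(k)$ turns $H_p$ into
\begin{equation}\label{Hw}
\Hw_{p,Q}=\tfrac12\Gamma^2+\dG(\om_Q)+p\cdot Q-\tfrac12Q^2-\ip v{f_Q},\qquad \Gamma=p-Q-m(Q)-\Pf+\vp(kf_Q).
\end{equation}
Proposition~\ref{spec} provides an open set $S\subset\R^3$ of full measure on which $E$ is analytic, $|\nabla E|<1$, and $\Hw_p:=\Hw_{p,\nabla E_p}$ has a unique normalized ground state $\phi_p$ with $\ip\Omega{\phi_p}>0$.

Our approximating sequence is built from classical trajectories. A smooth function of $(t,p)$ belongs to $\Sym^d$ if its derivatives $\pa_t^i\pa_p^\alpha$ are $O(t^{d-i+\eps})$ as $t\to\infty$, for every $\eps>0$, locally uniformly in $p\in S$. A \emph{drift} is a smooth, $O(3)$-covariant map $[0,\infty)\times S\ni(t,p)\mapsto p_t$ such that $|p_t-p|\le\frac12\min(1,\mathrm{dist}(p,\R^3\setminus S))$ and $p_t-p\in\Sym^{-\nu}$. It determines a trajectory, the classical field seen from this trajectory, and a total momentum:
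\begin{equation}\label{cl}
q_t=\int_0^t\nabla E_{p_s}ds,\quad b_t=-iv\int_0^te^{-i\om(t-s)+ik\cdot(q_t-q_s)}ds,\quad \mathsf P_t=p_t-m(\dot q_t)+\ip{b_t}{kb_t}.
\end{equation}
The drift is \emph{admissible with exponent} $\eta\in(0,\nu/2]$ if this momentum is nearly conserved:
\begin{equation}\label{adm}
\pa_t\mathsf P_t\in\Sym^{-3/2-\eta}.
\end{equation}
Fix a smooth function $0\le\zeta\le1$ equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. Inserting $\zeta(s/t)$ and $1-\zeta(s/t)$ into the integral for $b_t$ splits it into a \emph{radiated} part $\br_t$ and an \emph{attached} part $\ba_t$. For $h\in C_0^\infty(S)$ we define
\begin{align}
\psi_t&:=e^{iHt}e^{-i\Pf\cdot x}\int\frac{d^3p}{(2\pi)^{3/2}}\,h(p)\,T(t,x,p)\phi_p,\label{psi}\\
T(t,x,p)&:=e^{i(\tilde p_t\cdot(x-q_t)+\Sigma_t)}\,W\big(\br_te^{ik\cdot(x-q_t)}\big)W(\br_t)^*W(b_t),\label{T}
\end{align}
where
\[
\tilde p_t=p_t-m(\dot q_t)+\ip{\ba_t}{k\ba_t},\qquad \Sigma_t=\int_0^t\big(p_s\cdot\dot q_s-E_{p_s}-\Re\ip v{b_s+f_{\dot q_s}}\big)ds .
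\]

\begin{theorem}\label{main}
Let $0\le\mu<1/2$ and $\lambda\ne0$.
\begin{enumerate}
\item[(a)] There is an admissible drift with exponent $\eta=1/2-\mu$. If $\mu<1/4$, the trivial drift $p_t=p$ is admissible with exponent $1/2-2\mu$.
\item[(b)] Fix an admissible drift and $h\in C_0^\infty(S)$. Then $\psi_t\in\hil$ for large $t$, the limit $\psi^+=\lim_{t\to\infty}\psi_t$ exists, and for every $\eps>0$
\[
\|\psi_t-\psi^+\|_\hil=O(t^{-\eta+\eps}),\qquad \|\psi^+\|_\hil=\|h\|_2 .
\]
Hence $h\mapsto\psi^+$ extends to an isometry $\mathcal W^+:L^2(\R^3)\to\hil$.
\item[(c)] For $\psi^+=\mathcal W^+h$, $\rho\in C_0^\infty(\R^3)$ and $J\in C_0^\infty(\R^3\setminus\{0\})$,
\[
\lim_{t\to\infty}\big\langle e^{-iHt}\psi^+,\rho(x/t)W(e^{-i\om t}J)e^{-iHt}\psi^+\big\rangle=e^{-\|J\|^2/2}\!\int d^3p\,|h(p)|^2\rho(\nabla E_p)\,e^{2i\Im\ip{\beta^+_p}J},
\]
where $\beta_p^+=f_{\dot q_0}+\int_0^\infty e^{i\om s-ik\cdot q_s}\pa_sf_{\dot q_s}\,ds$. Moreover $\beta_p^+/f_{\nabla E_p}\to1$ as $k\to0$, so $\beta_p^+\notin L^2$.
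\end{enumerate}
\end{theorem}

Thus the electron leaves with velocity $\nabla E_p$, accompanied by the non-Fock coherent cloud $\beta_p^+$. Incoming states are obtained by time reversal.

For $\mu=0$ the sequence of \cite{BDG}, which we call $\psi_t^{\rm B}$, is given by \eqref{psi} with $T$ replaced by
\[
T^{\rm B}=e^{i(p\cdot x-E_pt+\gamma)}W\big(f(e^{-i\om t+ik\cdot x}-1)\big),\qquad \gamma=\int f^2\sin(\om t-k\cdot x)\,d^3k,\qquad f=f_{\nabla E_p}.
\]
For small $|\lambda|$ and $h$ supported in $|p|<1/3$, it is shown there that $\|\pa_t\psi_t^{\rm B}\|=O(t^{-3/2+\eps})$. The limit is shown to be non-zero when $|\lambda|$ is small depending on $h$. We obtain the following.

\begin{theorem}\label{bdg}
Let $\mu=0$, $\lambda\neq0$ and $h\in C_0^\infty(S)$. Then $\R\ni t\mapsto\psi_t^{\rm B}\in\hil$ is continuously differentiable, and $\|\pa_t\psi_t^{\rm B}\|_\hil=O(t^{-n})$ as $t\to\infty$ for every $n$. With $\mathcal W^+$ defined by the trivial drift,
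\[
\lim_{t\to\infty}\psi_t^{\rm B}=\mathcal W^+(e^{i\gamma^+}h),\qquad \gamma^+(p)=\frac{2\pi^2\lambda^2}{1-|\nabla E_p|^2}.
\]
In particular the limit has norm $\|h\|_2$. If $|\lambda|$ is small, $S$ contains the ball $|p|<1/3$.
\end{theorem}

Let us explain why $\mu>0$ calls for a new formula. The central observation of \cite{BDG} is that $T^{\rm B}\phi_p$ solves the Schr\"odinger equation up to the scalar potential
\begin{equation}\label{gint}
\gamma_{\rm int}=2\int vf\cos(\om t-k\cdot x)\,d^3k ,
\end{equation}
which decays rapidly inside the light cone. This decay is special to $\mu=0$. Already for $x=\nabla E_p=0$ one finds $\gamma_{\rm int}\sim4\pi\lambda^2\Gamma(\nu)\sin(\pi\mu)\,t^{-\nu}$, with Euler's $\Gamma$. So for $\mu>0$ the electron moves in a long-range potential of its own making, whose decay becomes arbitrarily slow as $\mu\to1/2$. It is accelerated, and this changes the cloud, which contains about $t^{2\mu}$ photons at time $t$. Condition \eqref{adm} makes the trajectory and the cloud consistent with each other. The step from the trivial drift to a general one parallels the step from Dollard's modifier \cite{Do64} to H\"ormander's \cite{Ho76} in potential scattering.

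From \cite{BDG} we take the use of $x$-dependent Weyl operators and the combination of Cook's method with stationary phase. Our spectral analysis adds one photon shell at a time, as in \cite{Pi03}. It is organized as a sequence of block diagonalizations (cf.\ \cite{FP20}), with a parameter tuned on nested domains (cf.\ \cite{BFS98}). To start it at large coupling we use semiconcavity of the mass shell and a compactness argument, following \cite{HHS,GLL01}.

Section~\ref{prel} states the spectral input and constructs admissible drifts. The two theorems are proved in Section~\ref{states}, and Section~\ref{concl} says what remains open. The appendices contain the spectral analysis and the stationary phase estimates.

\section{Preliminaries}\label{prel}

Let $\F^\infty$ be the space of vectors in $\bigcap_nD(N^n)$ without photons outside the unit ball, with the seminorms $\|N^n\cdot\|$. The operators $\Hf$, $\Pf$, $a^{(*)}(F)$ and $W(F)$ preserve $\F^\infty$ if $F\in L^2$ is supported in the unit ball. On this space
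\begin{equation}\label{weyl}
\begin{gathered}
W(F)W(F')=e^{-i\Im\ip F{F'}}W(F+F'),\qquad W(F)^*a(k)W(F)=a(k)+F(k),\\
\pa_sW(F_s)=W(F_s)\big(a^*(\pa_sF_s)-a(\pa_sF_s)+i\Im\ip{F_s}{\pa_sF_s}\big),
\end{gathered}
\end{equation}
see e.g.\ \cite[Lemma A.2]{BDG}. For $g=(g_1,g_2,g_3)$ supported in the unit ball and $0<r\le1$ we set
\[
|g|_r=\sum_{n\ge0}\big\|\one_{2^{-n-1}\le\om<2^{-n}}\,(\om^{-1/2}+\om^{1/2}/r)\,g\big\|_2 .
\]
We write $\Hw_p[g]$ for $\Hw_p$ with $\Gamma$ replaced by $\Gamma-\vp(g)$. These operators, and those in \eqref{Hw}, are defined by closed forms on $D(\Hf^{1/2})\cap D(\Pf)$.

\begin{proposition}\label{spec}
There is an open, $O(3)$-invariant set $S\subset\R^3$ of full measure with the following properties.
\begin{enumerate}
\item[(a)] On $S$ the function $E$ is real analytic, $|\nabla E|<1$, and the Hessian of $E$ has locally constant rank.
\item[(b)] $E_p$ is a simple eigenvalue of $\Hw_p$. Its normalized eigenvector can be chosen with $\ip\Omega{\phi_p}>0$, and then $S\ni p\mapsto\phi_p\in\F^\infty$ is smooth.
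\item[(c)] Let $p$ range over a compact subset of $S$. There is $c>0$ such that for $0<r\le1$ and $|g|_r\le c$ the vector
\[
\phi(p,r,g)=r\,(\Hw_p[g]-E_p+r)^{-1}\phi_p
\]
exists and is a smooth $\F^\infty$-valued function. Each derivative $\pa_p^\alpha(r\pa_r)^iD_g^l\phi$ is uniformly bounded in each seminorm, when increments of $g$ are measured by $|\cdot|_r$.
\item[(d)] If $\mu=0$ and $|\lambda|$ is small, $S$ contains the ball $|p|<1/3$.
\end{enumerate}
\end{proposition}

The proof occupies Appendices~\ref{appA} and~\ref{appB}.

We do not know that the Hessian is invertible. Write $E_p=e(|p|)$, so that the Hessian has the eigenvalues $e''$, $e'/|p|$, $e'/|p|$. On each component of $S$ its rank is therefore $3$, $2$ or $0$, and in the last two cases $e$ is affine. In a small ball $\B\subset S$ we call the level sets of $\nabla E$ \emph{leaves}. They are points, radial segments, or all of $\B$, respectively. By covariance, $p_t$ is parallel to $p$. Hence in the two degenerate cases $q_t=t\nabla E_p$, and $\br_t$, $\ba_t$, $\Sigma_t$ and $\tilde p_t-p_t$ are constant on leaves.

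\medskip
\noindent\textbf{Notation.} The letter $\eps$ denotes an arbitrarily small positive number. Constants $C,c>0$ may depend on $\eps$, on the model, on the drift, on orders of derivatives and on a compact subset of $S$ containing $p$. They never depend on $t$ or $x$. On such a compact set $|\dot q_t|\le\theta$ for some $\theta<1$. We write $e_k=k/|k|$.
\medskip

The classical field acts on the electron through the kernel $G(\tau,z)=2\int v^2\sin(\om\tau-k\cdot z)\,d^3k$. For any $\theta<1$,
\begin{equation}\label{G}
|\pa_{\tau,z}^\alpha G(\tau,z)|\le C(1+\tau)^{-1-\nu-|\alpha|}\qquad\text{if }|z|\le\theta\tau .
\end{equation}
Indeed, $\pa^\alpha G$ is an angular average of Fourier transforms of $\chi^2|k|^{\nu+|\alpha|}$ on the half-line, evaluated at $\pm(\tau-e_k\cdot z)$. Below $\nabla G$ is the gradient in $z$.

\begin{lemma}\label{force}
For a drift let $\mathcal R[q]=\pa_t(\ip{b_t}{kb_t}-m(\dot q_t))$. Then $\mathcal R[q]\in\Sym^{-1-\nu}$. If two drifts satisfy $\dot q-\dot{\tilde q}\in\Sym^{-d}$ with $\nu\le d\le1$, then $\mathcal R[q]-\mathcal R[\tilde q]\in\Sym^{-1-\nu-d}$.
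\end{lemma}

\begin{proof}
From $i\dot b=\om_{\dot q}b+v$ we get $\pa_t\ip b{kb}=2\Im\ip{kb}v=-\int_0^t\nabla G(\tau,q_t-q_{t-\tau})d\tau$. We also have
\[
\int_0^\infty\nabla G(\tau,\tau Q)\,d\tau=0,\qquad \frac12\int_0^\infty\tau^2\pa_i\pa_jG(\tau,\tau Q)\,d\tau=2\int\frac{k_ik_jv^2}{\om_Q^3}d^3k=\pa_im_j(Q).
\]
To see this, insert $e^{-\delta\tau}$, integrate over $\tau$ first, and let $\delta\to0$ by dominated convergence. Therefore
\[
\mathcal R[q]=\int_0^\infty\Big(1-\frac{\tau^2}2\ddot q_t\cdot\nabla\Big)\nabla G(\tau,\tau\dot q_t)\,d\tau-\int_0^t\nabla G(\tau,q_t-q_{t-\tau})\,d\tau .
\]
Split both integrals using $\zeta(\tau/t)$ and $1-\zeta(\tau/t)$.

In the first part the integrands combine to a Taylor remainder. It is an average of terms $\tau^3\dddot q\,\nabla^2G$ and $\tau^4\ddot q\,\ddot q\,\nabla^3G$. The derivatives of $q$ are taken at times in $[t/3,t]$, and $G$ is evaluated at $(\tau,\tau Q')$, where $Q'$ is an average of $\dot q$ over such times. By \eqref{G} the remainder is $O(t^{-2-\nu+\eps}(1+\tau)^{-\nu})$. Its integral is $O(t^{-1-2\nu+\eps})$.

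In the second part $\tau\ge t/3$, and \eqref{G} bounds each term by $Ct^{-1-\nu+\eps}$. We write its last term as an integral of $\nabla G(t-s,q_t-q_s)$ over $0\le s\le2t/3$. Then the operators $t\pa_t$ and $\pa_p$ preserve all these bounds. This proves the first claim.

For the second claim, differentiate the same expressions along the segment joining $q$ to $\tilde q$. The Taylor remainder becomes $O(t^{-2-d+\eps}(1+\tau)^{-\nu})$. In the second part, varying an argument of $G$ gains $t^{-d+\eps}$, because $q_s-\tilde q_s=O(t^{1-d+\eps})$ for $s\le t$. Varying $\ddot q_t$ gives $O(t^{-1-d+\eps}t^{-\nu})$. Every contribution is thus in $\Sym^{-1-\nu-d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
We have $\dot{\mathsf P}=\dot p_t+\mathcal R[q]$, so the claim about the trivial drift $p^{(0)}_t=p$ follows from Lemma~\ref{force}. Define recursively
\[
p^{(n+1)}_t=p+\big(1-\zeta(t/t_n(p))\big)\int_t^\infty\mathcal R[q^{(n)}](s)\,ds .
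\]
Here $t_n$ is a smooth radial function on $S$, chosen so large that $p^{(n+1)}$ is a drift. For $n\ge1$ and large $t$ we have $\dot{\mathsf P}^{(n)}=\mathcal R[q^{(n)}]-\mathcal R[q^{(n-1)}]$. By Lemma~\ref{force} and induction, this lies in $\Sym^{-1-\nu-\min(n\nu,1)}$. For $n\nu\ge1$ we obtain \eqref{adm} with $\eta=\nu/2$.
\end{proof}

\section{Infraparticle states}\label{states}

Fix an admissible drift and a small closed ball $\B\subset S$, and let $t$ be large. We abbreviate
\[
y=x-q_t(p),\qquad Q=\dot q_t,\qquad f=f_Q,\qquad u=e^{-i\om t+ik\cdot x}.
\]
We begin with the oscillatory integrals $I_T[w](x)=(2\pi)^{-3/2}\int_\B T(t,x,p)\,w\,d^3p$.

Let $T=e^{i\Theta}W(F)$, where $\Theta$ and $F$ are smooth functions of $(t,x,p)$ and $F$ is supported in the unit ball. By \eqref{weyl},
\begin{equation}\label{dT}
\pa_pT=T\big(iY+a^*(\pa_pF)-a(\pa_pF)\big),\qquad Y=\pa_p\Theta+\Im\ip F{\pa_pF}.
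\end{equation}
We call $T$ a \emph{modifier} if the following conditions hold, with $\pa_p$ taken at fixed $x$.
\begin{itemize}
\item[(T1)] $\|\pa_p^\alpha F\|_2\le C(t+|y|)^{\mu+\eps}$ and $|\pa_p^\alpha Y|\le C(t+|y|)^{1+\eps}$.
\item[(T2)] $|Y-y|\le Ct^{-\eta+\eps}(t^{1/2}+|y|)$.
\item[(T3)] $F$ is constant on leaves, and so is $\Theta-p_t\cdot y$ or $\Theta-p\cdot y$.
\end{itemize}
An \emph{amplitude of order $d$} is a smooth $\F^\infty$-valued function $w(t,y,p)$, supported in the interior of $\B$, with the following two properties for some $c_0>0$. For $|y|\le c_0t$, with $\pa_p$ taken at fixed $y$,
\begin{equation}\label{amp}
\|N^n\pa_p^\alpha\pa_y^{\alpha'}w\|\le Ct^{d+\eps-|\alpha'|/2}(1+y^2/t).
\end{equation}
For $|y|\ge c_0t$, with $\pa_p$ taken at fixed $x$, $\|N^n\pa_p^\alpha w\|\le Cy^2$.

The vector field $p\mapsto q_t(p)$ is radial and covariant, hence a gradient on $\B$. So there is a phase $\Theta_0=p\cdot x-\Sigma^0_t(p)$ with $\pa_p\Theta_0=y$, and $e^{i\Theta_0}$ is a modifier. We put $\Phi_t[h]=I_{e^{i\Theta_0}}[h\phi]$. By Plancherel's theorem $\|\Phi_t[h]\|_\hil=\|h\|_2$. Finally, let $y_0$ be the component of $y$ tangent to the leaf through $p$, and for small $\delta>0$ set
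\[
\zeta_\delta=\zeta(|y|/t^{1/2+\delta})\,\zeta(|y_0|/t^\delta).
\]

\begin{lemma}\label{sp}
Let $T$ be a modifier and $w$ an amplitude of order $d$.
\begin{enumerate}
\item[(a)] For all $n$ we have $\|I_T[(1-\zeta_\delta)w]\|_\hil=O(t^{-n})$. Moreover $\|\int_\B\zeta_\delta\,d^3p\|_{L^2(\R^3_x)}\le Ct^{3\delta}$. Consequently $\|I_T[w]\|_\hil\le Ct^{d+\eps}$.
\item[(b)] There are maps $\R^3\ni x\mapsto p_x\in\B$, with Lipschitz constant at most $C/t$, for which the unitaries $\hat T(x)=(e^{-i\Theta_0}T)(t,x,p_x)$ satisfy
\[
I_T[h\phi]-\hat T\Phi_t[h]\to0,\qquad \rho(x/t)\varrho(p_x)\Phi_t[h]-\Phi_t[\rho(\nabla E)\varrho h]\to0\qquad\text{in }\hil .
\]
Here $h$ is smooth and supported in the interior of $\B$, $\rho\in C_0^\infty(\R^3)$, and $\varrho$ is any Lipschitz function which is constant on leaves.
\end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{appC}. We turn to the classical fields. They obey
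\begin{equation}\label{eqb}
i\pa_t\br=\om_Q\br+j,\quad i\pa_t\ba=\om_Q\ba+v-j,\quad j=v\int_0^t\pa_t[\zeta(s/t)]\,e^{-i\om(t-s)+ik\cdot(q_t-q_s)}ds .
\end{equation}
We set $\beta_t=e^{i\om t-ik\cdot q_t}\br_t$, so that $\br e^{ik\cdot y}=\beta_tu$, and $g=k(\ba+f)$.

\begin{lemma}\label{fields}
For $t\ge1$, $D=(t\pa_t)^i\pa_p^\alpha$ and all $n$,
\begin{gather}
|\pa_p^\alpha\beta_t|+|D\ba|\le C|v|\min(t,\om^{-1}),\qquad |Dj|\le C|v|(1+t\om)^{-n},\label{f1}\\
|D(\ba+f)|\le C\frac{|v|}\om\Big(\frac{t^{-\nu+\eps}}{1+t\om}+\frac1{(1+t\om)^2}\Big).\label{f2}
\end{gather}
For $k\ne0$ we have $\beta_t(k)\to\beta_p^+(k)$, uniformly in $p\in\B$.
\end{lemma}

\begin{proof}
In $\ba$ substitute $z=(t-s-e_k\cdot(q_t-q_s))/t$. This gives $\ba=-ivt\int_0^\infty A(z)e^{-it\om z}dz$ with $A=(1-\zeta(s/t))/(1-e_k\cdot\dot q_s)$. The function $A$ vanishes for $z\ge2$, and all $D\pa_z^lA$ are bounded. Furthermore $A(0)=\om/\om_Q$ and $A'(0)\in\Sym^{-\nu}$. Integration by parts gives
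\[
\ba+f=-\frac v\om\int_0^\infty A'(z)e^{-it\om z}dz ,
\]
and two more integrations give \eqref{f2}. When $t\pa_t$ falls on the exponential, it acts on the integrand as $-\pa_z\circ z$, which preserves the properties just used. The bound on $D\ba$ follows from the two integral formulas. The same substitution turns $j$ into $v\int\tilde A(z)e^{-it\om z}dz$, where $\tilde A$ is supported away from $z=0$. This gives the bound on $j$.

In $\beta_t$ substitute $z=s-e_k\cdot q_s$. Then $\beta_t=-iv\int_0^\infty B(z)e^{i\om z}dz$ with $B=\zeta(s/t)/(1-e_k\cdot\dot q_s)$. At fixed $z$ we have $\pa_p^\alpha s=O(s)$, and $\ddot q\in\Sym^{-1-\nu}$. So each $\pa_p^\alpha B$ is supported in $[0,2t]$ and has supremum and total variation bounded uniformly in $t$. This gives \eqref{f1}. After one integration by parts, the term containing $\zeta'$ is $O(1/t)$ at fixed $k\ne0$, by a further integration by parts. The other terms converge to $\beta^+_p$.
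\end{proof}

Since $\int_{\om<\si}v^2/\om\le C\si^\nu$, Lemma~\ref{fields} implies
\begin{equation}\label{f3}
\begin{gathered}
|Dg|_{1/t}\le Ct^{-\nu/2+\eps},\qquad \|\om^nDj\|_2\le Ct^{-n-(1+\nu)/2},\\
\int|v|\,|D(\ba+f)|\,d^3k\le Ct^{-\nu+\eps},\qquad \tilde p_t-p\in\Sym^{-\nu}.
\end{gathered}
\end{equation}
For the last statement note that $\tilde p_t-p_t=\int k(|\ba|^2-f^2)\,d^3k$. We also have
\[
2\Re\ip v{\br e^{ik\cdot y}}=-\int_0^t\zeta(s/t)\,G(t-s,y+q_t-q_s)\,ds .
\]
So for $|y|\le c_0t$, where $c_0=(1-\theta)/6$, estimates \eqref{G} and \eqref{f1} give, at fixed $y$,
\begin{equation}\label{f4}
\big|\pa_p^\alpha\pa_y^{\alpha'}\Re\ip v{\br e^{ik\cdot y}}\big|+\big|\pa_p^\alpha\pa_y^{\alpha'}\ip\ba{je^{ik\cdot y}}\big|\le Ct^{-\nu-|\alpha'|+\eps}.
\end{equation}

From now on $T$ is the operator \eqref{T}. By \eqref{weyl} and \eqref{eqb},
\begin{gather}
T=e^{i(\tilde p_t\cdot y+\vartheta)}W(\beta_tu)W(\ba),\qquad \vartheta=\Sigma_t+\Im\ip\br\ba,\label{T2}\\
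\dot\vartheta=p_t\cdot Q-E_{p_t}-\Re\ip v{f+b+\br}+\Re\ip bj.\label{theta}
\end{gather}

\begin{lemma}\label{mod}
$T$ is a modifier.
\end{lemma}

\begin{proof}
Here $F=\beta_tu+\ba$, and (T3) was noted in Section~\ref{prel}. Let a prime denote a partial derivative in $p$. By \eqref{T2} the corresponding component of $Y$ is
\begin{equation}\label{Y}
Y=\tilde p_t'\cdot y-\tilde p_t\cdot q_t'+\vartheta'+\Im\big(\ip{\beta_t}{\beta_t'}+2\ip\ba{\beta_t'u}+\ip\ba{(\ba)'}\big).
\end{equation}
We have $|\pa_p^\alpha b|\le C(1+t\om)^{|\alpha|}|v|/\om$ by \eqref{f1}. Hence \eqref{theta}, \eqref{f1} and \eqref{f4} give $\pa_p^\alpha\vartheta=O(t^{1+\eps})$. Now (T1) follows from \eqref{f1}, because $\|v\min(t,\om^{-1})\|_2\le Ct^{\mu+\eps}$.

To prove (T2), insert $\beta_t'u=((\br)'-ik\cdot q_t'\,\br)e^{ik\cdot y}$ into \eqref{Y}. At $y=0$ we obtain
\[
Y_0=\Sigma_t'+\Im\ip b{b'}-q_t'\cdot\mathsf P_t .
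\]
This expression vanishes at $t=0$. Using $\nabla E_{p_t}=Q$, $\ip v{f'}=Q'\cdot m(Q)$ and $i\dot b=\om_Qb+v$, we find
\[
\pa_t\Sigma_t'=Q'\cdot(p_t-m(Q))-\Re\ip v{b'},\qquad \pa_t\Im\ip b{b'}=\Re\ip v{b'}+Q'\cdot\ip b{kb}.
\]
The sum is $Q'\cdot\mathsf P_t$. Hence $\pa_tY_0=-q_t'\cdot\dot{\mathsf P}_t$, and \eqref{adm} gives $|Y_0|\le Ct^{1/2-\eta+\eps}$. Finally,
\[
|Y-Y_0-\tilde p_t'\cdot y|\le C\int\frac{v^2}{\om^2}\min(1,\om|y|)\,d^3k\le C(1+|y|)^{1-\nu+\eps}\le Ct^{-\nu/2+\eps}(t^{1/2}+|y|).
\]
Since $\tilde p_t-p\in\Sym^{-\nu}$, this proves (T2).
\end{proof}

Let $\tilde H=e^{i\Pf\cdot x}He^{-i\Pf\cdot x}=\frac12(-i\nabla_x-\Pf)^2+\Hf+\vp(v)$. We apply Cook's method not to $\phi_p$ but to the corrected vector
\[
\phi^\sharp=\phi(p_t,1/t,g).
\]
It is defined for large $t$ by Proposition~\ref{spec}(c) and \eqref{f3}.

\begin{lemma}\label{err}
Let $h$ be smooth and supported in the interior of $\B$. Then $h(\phi^\sharp-\phi_p)$ is an amplitude of order $-\nu/2$. Moreover, pointwise in $(t,x,p)$, we have $(i\pa_t-\tilde H)T\phi^\sharp=Tw$, where $hw$ is an amplitude of order $-1-\eta$.
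\end{lemma}

\begin{proof}
We move the factors of \eqref{T2} through $i\pa_t-\tilde H$ using \eqref{weyl}. The factor $W(\beta_tu)$ commutes with $-i\nabla_x-\Pf$. Since $i\pa_t(\beta_tu)=\om\beta_tu+je^{ik\cdot y}$, it produces the additional terms
\[
\vp(je^{ik\cdot y})+\Re\ip\br j-2\Re\ip v{\br e^{ik\cdot y}} .
\]
The phase replaces $-i\nabla_x$ by $\tilde p_t$, as $W(\ba)\phi^\sharp$ does not depend on $x$. It also adds $-\dot{\tilde p}_t\cdot y+\tilde p_t\cdot Q-\dot\vartheta$. The factor $W(\ba)$ turns $\tilde p_t-\Pf$ into
\[
\pi=\tilde p_t-\Pf-\vp(k\ba)-\ip\ba{k\ba}=Q+\Gamma-\vp(g),
\]
with $\Gamma$ taken at $(p_t,Q)$. We write $\frac12\pi^2=\frac12(\Gamma-\vp(g))^2+Q\cdot\pi-\frac12Q^2$. By \eqref{eqb}, the remaining terms linear in the field add up to $\vp(j(e^{ik\cdot y}-1))$. The scalar terms add up to
\[
V(y)-\dot\vartheta+\tfrac12Q^2+\Re\ip\br j-\Re\ip\ba{v+j},
\]
where
\[
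V(y)=-\dot{\tilde p}_t\cdot y-2\Re\ip v{\br e^{ik\cdot y}}+2\Re\ip\ba{je^{ik\cdot y}}.
\]
With \eqref{theta} and \eqref{Hw} we arrive at
\begin{equation}\label{w}
w=i\pa_t\phi^\sharp-(\Hw_{p_t}[g]-E_{p_t})\phi^\sharp+\vp\big(j(e^{ik\cdot y}-1)\big)\phi^\sharp+(V(y)-V(0))\phi^\sharp .
\end{equation}

Recall that $\phi(p,r,0)=\phi_p$. By Proposition~\ref{spec}(c) and \eqref{f3}, all derivatives $D(\phi^\sharp-\phi_{p_t})$ are $O(t^{-\nu/2+\eps})$ in $\F^\infty$. By Proposition~\ref{spec}(b), all $D(\phi_{p_t}-\phi_p)$ are $O(t^{-\nu+\eps})$. This proves the first claim. It also shows that the first two terms of \eqref{w} have order $-1-\nu/2$, because
\[
(\Hw_{p_t}[g]-E_{p_t})\phi^\sharp=t^{-1}(\phi_{p_t}-\phi^\sharp).
\]
The third term has the same order, by \eqref{f3} and $|e^{ik\cdot y}-1|\le\om|y|$. For the last term, \eqref{eqb} gives $\pa_t\ip\ba{k\ba}=2\Im\ip{k\ba}{v-j}$. Therefore
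\[
\nabla V(0)=-\dot{\tilde p}_t+2\Im\ip v{k\br}-2\Im\ip\ba{kj}=-\pa_t(p_t-m(Q))-2\Im\ip{kb}v=-\dot{\mathsf P}_t .
\]
Now \eqref{adm}, \eqref{f4} and Taylor's formula in $y$ give \eqref{amp} with $d=-1-\eta$. The crude bound required for $|y|\ge c_0t$ follows from \eqref{f1}, from $\br e^{ik\cdot y}=\beta_tu$, and from \eqref{f4} at $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b),(c)]
\emph{Convergence.} By a partition of unity we may assume that $h$ is supported inside a small ball $\B$. Put $\Psi_t=I_T[h\phi^\sharp]$. By Lemmas~\ref{sp}, \ref{mod} and~\ref{err}, both $\Psi_t$ and $I_T[hw]$ are locally bounded in $\hil$, and $(i\pa_t-\tilde H)\Psi_t=I_T[hw]$ pointwise in $x$. We test this equation against smooth functions of compact support in $x$ and in the photon momenta, with finitely many photons. These form a core for $\tilde H$. So $\Psi_t$ is a weak solution, and Duhamel's formula holds:
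\[
e^{i\tilde Ht_2}\Psi_{t_2}-e^{i\tilde Ht_1}\Psi_{t_1}=-i\int_{t_1}^{t_2}e^{i\tilde Ht}I_T[hw]\,dt .
\]
The integrand has norm $O(t^{-1-\eta+\eps})$, and $\|\Psi_t-I_T[h\phi]\|=O(t^{-\nu/2+\eps})$. This proves convergence with the stated rate.

\emph{Reduction of (c).} Let $h\in C_0^\infty(S)$. Split it into pieces so small that any two either have disjoint supports or are supported in a common ball $\B$. By Lemma~\ref{sp}(b) it suffices to find, for two such pieces, the limit of
\begin{equation}\label{pair}
\big\langle\hat T_1\Phi_t[h_1],\,\rho(x/t)W(Ju)\,\hat T_2\Phi_t[h_2]\big\rangle .
\end{equation}
We use two facts. First, $h_i\phi$ can be approximated in $L^2(\operatorname{supp}h_i;\F)$ by finite sums of vectors $\tilde h_i(p)W(J_i)\Omega$ with $J_i\in C_0^\infty(\R^3\setminus\{0\})$. By Plancherel's theorem the resulting error in $\Phi_t[h_i]$ is small uniformly in $t$. Second,
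\begin{equation}\label{RL}
\sup_x\Big|\int Z(k)\,u\,d^3k\Big|\to0\quad\text{as }t\to\infty,\text{ uniformly for $Z$ in compact subsets of }L^1 .
\end{equation}
For $Z\in C_0^\infty(\R^3\setminus\{0\})$ this is the decay of free waves, and the general case follows by density. By Lemma~\ref{fields}, $\ba\to-f_{\nabla E_p}$ and $\beta_t\to\beta_p^+$, with the majorant $C|v|/\om$. So \eqref{RL} applies to $\ip\ba{Ju}$ and to $\ip{\ba(p)}{k\beta_t(p')u}$, uniformly in $p$ and $p'$.

\emph{Pieces in a common ball.} Here $\hat T_1=\hat T_2=\hat T$, and by \eqref{weyl} and \eqref{RL},
\[
\hat T^*W(Ju)\hat T=(\varrho(p_x)+o(1))\,W(Ju),\qquad \varrho(p)=e^{2i\Im\ip{\beta_p^+}J},
\]
uniformly in $x$. The function $\varrho$ is constant on leaves, and Lipschitz by \eqref{f1}. By Lemma~\ref{sp}(b), expression \eqref{pair} equals $\ip{\Phi_t[h_1]}{W(Ju)\Phi_t[\rho(\nabla E)\varrho h_2]}+o(1)$. We now use
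\begin{equation}\label{coh}
\ip{W(A_1)\Omega}{W(Z)W(A_2)\Omega}=e^{-\|Z\|^2/2+\ip{A_1}Z-\ip Z{A_2}}\ip{W(A_1)\Omega}{W(A_2)\Omega}
\end{equation}
with $A_i=J_i$ and $Z=Ju$. By the two facts above, $W(Ju)$ may be replaced by $e^{-\|J\|^2/2}$. The limit is therefore $e^{-\|J\|^2/2}\int\bar h_1h_2\,\rho(\nabla E)\varrho\,d^3p$.

\emph{Pieces with disjoint supports.} These may have equal velocities, so they need not separate in space. After the approximation above, \eqref{pair} is a finite sum of integrals $\int\overline{\Xi_1}\,M\,\Xi_2\,d^3x$. The scalar functions $\Xi_i$ are bounded in $L^2$, their Fourier transforms are supported in $\operatorname{supp}h_i$, and
\[
M(x)=\rho(x/t)\ip{\hat T_1(x)W(J_1)\Omega}{W(Ju)\hat T_2(x)W(J_2)\Omega}.
\]
We claim that the Lipschitz constant of $M$ tends to zero. The factor $\rho(x/t)$ contributes $O(1/t)$. The dependence on $x$ through the maps $p_x$ contributes $O(t^{-\eta+\eps})$, by \eqref{dT}, (T1) and (T2). At fixed $p$, the operator $e^{-i\Theta_0}T$ equals $e^{i(\tilde p_t-p)\cdot x}W(\beta_tu)W(\ba)$ up to an $x$-independent phase. Here $\tilde p_t-p\to0$. For the Weyl operators we apply \eqref{coh} with $A_i=J_i+\ba_i$ and $Z=(J+\beta_{t,2}-\beta_{t,1})u$. The matrix element has modulus at most one, and its logarithmic derivative in $x$ tends to zero uniformly by \eqref{RL}. This proves the claim.

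Now choose $\tilde\chi\in C_0^\infty$ equal to one on $\operatorname{supp}h_2$ and to zero on $\operatorname{supp}h_1$. The integral equals $\ip{\Xi_1}{[M,\tilde\chi(-i\nabla)]\Xi_2}$. The norm of the commutator is at most a constant times the Lipschitz constant of $M$. So \eqref{pair} tends to zero.

This proves the formula in (c) for $h\in C_0^\infty(S)$. By Lemma~\ref{sp}(a), $I_T[h\phi]$ is asymptotically supported in $|x|\le t$. Taking $J=0$ and $\rho=1$ on the unit ball we get $\|\psi^+\|=\|h\|_2$. The formula extends to $L^2(\R^3)$ by density. The behaviour of $\beta_p^+$ at $k=0$ follows by dominated convergence, since $\ddot q$ is integrable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bdg}]
We use the trivial drift, so that $\eta=1/2$ and $Q=\nabla E_p$. For $T^{\rm B}$ we have $F^{\rm B}=f(u-1)$ and $Y=y+\pa_p\gamma$. Since $|u-1|\le\min(2,\om(|t|+|x|))$,
\[
|\pa_p^\alpha\gamma|+\|\pa_p^\alpha F^{\rm B}\|_2^2\le C\log(2+|t|+|x|).
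\]
So $T^{\rm B}$ is a modifier. The computation in \cite[Section 3]{BDG} gives, pointwise in $x$,
\[
(i\pa_t-\tilde H)T^{\rm B}\phi_p=-\gamma_{\rm int}T^{\rm B}\phi_p .
\]
It uses only \eqref{weyl} and the eigenvalue equation, so it is valid for our $\phi_p\in\F^\infty$. For bounded $t$ we have $Y=x+O(\log|x|)$ at large $|x|$. The integration by parts of Appendix~\ref{appC} then shows that $I_{T^{\rm B}}[h\phi]$ and $I_{T^{\rm B}}[\gamma_{\rm int}h\phi]$ decay rapidly in $x$, locally uniformly in $t$. By Duhamel's formula $\psi_t^{\rm B}$ is continuously differentiable, and
\[
\pa_t\psi_t^{\rm B}=e^{iHt}e^{-i\Pf\cdot x}I_{T^{\rm B}}[i\gamma_{\rm int}h\phi].
\]
All $p$-derivatives of $\gamma_{\rm int}$ are bounded. For $\mu=0$ the radial integral in \eqref{gint} is $\int_0^\infty\chi^2\cos(|k|(t-e_k\cdot x))\,d|k|$, which is a Schwartz function of $t-e_k\cdot x$. Hence $\gamma_{\rm int}h\phi$ is an amplitude of every negative order, and Lemma~\ref{sp}(a) gives the decay.

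To identify the limit, put $\gamma_0=\int f^2\sin(\om_Qt)\,d^3k$. We have $b+f=fe^{-i\om_Qt}$ and $\Sigma_t=(p\cdot Q-E_p)t-\gamma_0$. Therefore
\begin{align*}
F^{\rm B}-F&=(\ba+f)(e^{ik\cdot y}-1),\\
\Theta^{\rm B}-\Theta&=2\gamma_0+(p-\tilde p_t)\cdot y-\Im\ip f{(b+f)(e^{ik\cdot y}-1)}-\Im\ip\ba{\br(e^{ik\cdot y}-1)} .
\end{align*}
In the last two terms write $b+f=\br+(\ba+f)$. What remains after cancellation contains a factor $\ba+f$. So by \eqref{f2} and \eqref{f3}, the quantities $\|F^{\rm B}-F\|_2$, $\Im\ip F{F^{\rm B}}$ and $\Theta^{\rm B}-\Theta-2\gamma_0$ are all $O(|y|t^{-1+\eps})$. By the Dirichlet integral,
\[
2\gamma_0\to\frac{\pi\lambda^2}2\int_{S^2}\frac{d\Omega(e_k)}{(1-e_k\cdot Q)^2}=\gamma^+ .
\]
This convergence is rapid, since $2\pa_t\gamma_0=\gamma_{\rm int}|_{y=0}$. On the support of $\zeta_\delta$ we obtain $\|(T^{\rm B}-e^{i\gamma^+}T)\phi_p\|\le Ct^{-1/2+2\delta}$. Lemma~\ref{sp}(a) now shows that $I_{T^{\rm B}}[h\phi]-I_T[e^{i\gamma^+}h\phi]\to0$. The last statement of the theorem is Proposition~\ref{spec}(d).
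\end{proof}

\section{Conclusions}\label{concl}

Infraparticle states exist for every infrared singular power law compatible with a lower bound on the energy. Neither the coupling nor the momentum has to be small. The rapid decay of the cloud inside the light cone, which drives the argument of \cite{BDG}, is thus not needed for existence. When it is present, it yields convergence faster than any power. As usual in long-range scattering, $\mathcal W^+$ depends on the choice of comparison dynamics, here on the drift.

Several questions are not settled here. We have not added hard photons to the states, and we make no claim about asymptotic completeness. The ultraviolet cut-off is kept throughout. We do not know whether the rate in Theorem~\ref{main} is optimal. Finally, our estimates lose small powers of $t$. They therefore do not cover form factors for which $\int v^2/\om$ converges only by a logarithmic margin.

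\appendix

\section{The model with an infrared cut-off}\label{appA}

Let $v_\si=v\one_{\om\ge\si}$. Let $H_{p,\si}$ be the corresponding fiber Hamiltonian on the Fock space over $\{|k|\ge\si\}$, and let $E_\si(p)$ be the bottom of its spectrum. Then $-\|v/\sqrt\om\|_2^2\le E_\si(p)\le p^2/2$, and $E_\si(p)-p^2/2$ is radial and concave. For $|k|\ge\si$ we have the standard relations
\begin{equation}\label{pull}
E_\si(p-k)+|k|\ge E_\si(p),\qquad a(k)H_{p,\si}=(H_{p-k,\si}+|k|)a(k)+v(k).
\end{equation}
The first follows by adding to a trial vector a photon with momentum concentrated near $k$.

\begin{lemma}\label{lip}
For every $R$ there is $\theta<1$ such that $E_\si(p+\xi)\ge E_\si(p)-\theta|\xi|$ for $|p|\le R$, all $\xi\in\R^3$ and all small $\si$.
\end{lemma}

\begin{proof}
For large $|\xi|$ this follows from the two bounds on $E_\si$. So it suffices to bound $|Q|$ away from $1$, where $Q=\nabla E_\si(p)$ and $p$ is a point of differentiability in a given ball.

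Take unit vectors $\psi_n$ in the spectral subspace of $K=H_{p,\si}-E_\si(p)$ for $[0,1/n]$. Then $\ip{\psi_n}{\Hf\psi_n}\le C$, uniformly in $\si$ and $p$, and $\Hf^{1/2}K\psi_n\to0$. Any limit point $Q'$ of $\ip{\psi_n}{(p-\Pf)\psi_n}$ satisfies $E_\si(p+\xi)\le E_\si(p)+Q'\cdot\xi+\xi^2/2$, so $Q'=Q$. The operator $K(k)=H_{p-k,\si}-E_\si(p)+|k|$ is non-negative, and its expectation in $\psi_n$ tends to $\om_Q+k^2/2$. In particular $|Q|\le1+\si/2$.

By \eqref{pull}, $v(k)\psi_n=a(k)K\psi_n-K(k)a(k)\psi_n$. Apply $(K(k)+s)^{-1}$ with $s>0$, pair with $\psi_n$, and use Jensen's inequality:
\[
\frac{|v(k)|}{\ip{\psi_n}{K(k)\psi_n}+s}\le\|a(k)\psi_n\|+s^{-1}\|a(k)K\psi_n\| .
\]
Square, integrate against $\om$, and let first $n\to\infty$ and then $s\to0$. We get
\[
\int_{\om\ge\si}\frac{\om v^2}{(\om_Q+k^2/2)^2}\,d^3k\le C .
\]
If the lemma failed, Fatou's lemma would give this bound with $\si=0$ and $|Q|=1$. But the integral is then at least $c\int_0^1v^2\,d|k|=\infty$.
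\end{proof}

\begin{lemma}\label{PF}
On the Fock space over $\{v\ne0\}$, a ground state of $\Hw_{p,Q}$ is unique up to a factor and is not orthogonal to $\Omega$.
\end{lemma}

\begin{proof}
Let $X$ be the Poisson point process with intensity $f^2d^3k$, where $f=f_Q$. The chaos expansion \cite[Chapter 18]{LP17} identifies this Fock space with the $L^2$-space of $X$. It sends the exponential vector of $F$ to $e^{\int fF}\prod_{k\in X}(1-F(k)/f(k))$, and $\Omega$ to $1$.

Two facts are checked on exponential vectors. First, $\Pf-\vp(kf)+m(Q)$ becomes multiplication by $\sum_{k\in X}k$. Second, $e^{-s\dG(\om_Q)}$ becomes the Markov operator which keeps each point with probability $e^{-s\om_Q}$ and adds an independent Poisson process of intensity $(1-e^{-s\om_Q})f^2$.

This semigroup preserves positivity and fixes only the constants, so it is irreducible. By \eqref{Hw}, $\Hw_{p,Q}$ is the form sum of its generator and a potential which is bounded below. The form domain of the sum is a form core for $\dG(\om_Q)$. Such a perturbation preserves positivity and irreducibility of the semigroup \cite[Theorem XIII.45]{RS4}. Hence a ground state is unique and strictly positive \cite[Theorem XIII.43]{RS4}.
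\end{proof}

Let $M\ge\max(2,|\lambda|)$. We call $\bar p$, with $|\bar p|\le M$, an \emph{$(M,\si)$-good} point if $\bar Q=\nabla E_\si(\bar p)$ exists and
\begin{align}
E_\si(\bar p+\xi)&\ge E_\si(\bar p)+\bar Q\cdot\xi-M\xi^2&&\text{for }|\xi|\le1/M,\label{g1}\\
E_\si(p+\xi)&\ge E_\si(p)-(1-1/M)|\xi|&&\text{for }|p-\bar p|\le1/M,\ \xi\in\R^3.\label{g2}
\end{align}
In the estimates at a good point, constants depend only on $M$, $\mu$ and $\chi$, unless stated otherwise. On the full Fock space define
\[
L=\tfrac12(\bar p-\Pf)^2+\Hf+\vp(v_\si)-E_\si(\bar p),\qquad \Gamma_0=\bar p-\Pf-\bar Q .
\]
Let $L(k)$ be $L$ with $\Pf$, $\Hf$ replaced by $\Pf+k$, $\Hf+|k|$. By \eqref{g2},
\begin{equation}\label{L1}
L\ge M^{-1}\dG(\om\one_{\om<\si}),\qquad L(k)\ge|k|/M .
\end{equation}
For $r>0$ put $\|\psi\|_r^2=\ip\psi{(L+r)\psi}$. For a sesquilinear form $B$ put $\|B\|_r=\sup|\ip\psi{B\psi'}|/(\|\psi\|_r\|\psi'\|_r)$.

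By \eqref{g2}, $L+\xi\cdot(\Gamma_0+\bar Q)+\xi^2/2\ge E_\si(\bar p+\xi)-E_\si(\bar p)$ for $|\xi|\le1/M$. With \eqref{g1} this gives $\pm\xi\cdot\Gamma_0\le L+C\xi^2$. We also have $\Gamma_0^2+\Hf\le C(L+1)$. Use the first inequality with $|\xi|=\sqrt r/M$ if $r\le1$, and the second if $r\ge1$. This gives the first bound in
\begin{equation}\label{L2}
\|\Gamma_0\|_r\le Cr^{-1/2}\quad(r>0),\qquad c(L+|k|)\le L(k)\le C(L+|k|)\quad(|k|\le1).
\end{equation}
It implies $\pm k\cdot\Gamma_0\le\frac12L+Ck^2$, and together with \eqref{L1} this gives the second bound.

\begin{lemma}\label{gap}
Fix $M$ and $\lambda$. If $\si$ is small enough, then at every $(M,\si)$-good point
\begin{equation}\label{g3}
\text{the spectral projection of $H_{\bar p,\si}-E_\si(\bar p)$ for $[0,\si/2M]$ has rank one.}
\end{equation}
\end{lemma}

\begin{proof}
Suppose the rank exceeds one along a sequence $\si\to0$. We may assume that $\bar p$, $\bar Q$ and $E_\si(\bar p)$ converge to $p$, $Q$ and $E_*$. Conjugate by $W(f)$, where $f=f_{\bar Q}\one_{\om\ge\si}$. Denote the images of $L$, $L(k)$, $\Gamma_0$ and of the spectral subspace by $K_\si$, $K_\si(k)$, $\Gamma_\si$ and $\mathcal V_\si$. For $\psi\in\mathcal V_\si$ and $|k|\ge\si$, relation \eqref{pull} becomes
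\begin{equation}\label{pt}
a(k)\psi=K_\si(k)^{-1}a(k)K_\si\psi-f(k)K_\si(k)^{-1}(k\cdot\Gamma_\si-k^2/2)\psi .
\end{equation}
By \eqref{L2} the last term has norm at most $C|v|\om^{-1/2}\|\psi\|$. For a Borel set $\Delta$, let $n_\Delta$ be the supremum of $\|\dG(\one_\Delta)^{1/2}\psi\|$ over unit vectors in $\mathcal V_\si$. It is finite because $N\le\Hf/\si$ there. Since $K_\si\psi\in\mathcal V_\si$, \eqref{pt} and \eqref{L1} give $n_\Delta\le\frac12n_\Delta+C\|\one_\Delta v/\sqrt\om\|_2$. So $\|N^{1/2}\psi\|\le C$, and the expected number of photons with $|k|<\tau$ is $O(\tau^\nu)$.

On $\tau\le|k|\le1$, the first term of \eqref{pt} is $O(\si/\tau)$ in $L^2(d^3k;\F)$. The second is Lipschitz in $k$, uniformly in $\si$, by the resolvent identity. Hence for every $\eps$ there is a finite rank projection $\Pi$ onto step functions such that $\ip\psi{\dG(1-\Pi)\psi}\le\eps$, for all unit vectors $\psi\in\mathcal V_\si$ and small $\si$. Together with the bound on $N$, this puts all these vectors within $O(\sqrt\eps)$ of a fixed finite-dimensional space.

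Consequently, a subsequence of orthonormal pairs in $\mathcal V_\si$ converges in norm. The limits contain no photons where $v=0$. The forms $K_\si\ge0$ converge to $K=\Hw_{p,Q}-E_*$, with errors bounded by $o(1)(1+\Hf+\Pf^2)\le o(1)(K_\si+1)$. So $K\ge0$, and by lower semicontinuity both limit vectors lie in its kernel. This contradicts Lemma~\ref{PF}.
\end{proof}

\section{Proof of Proposition~\ref{spec}}\label{appB}

Fix an $(M,\si)$-good point $\bar p$ satisfying \eqref{g3}, with $\si\le1$. The kernel of $L$ is then spanned by a unit vector $\Psi_0$ without photons below $\si$. By \eqref{L2}, $\ip{\Psi_0}{\Gamma_0\Psi_0}=0$.

Put $\si_j=2^{-j}\si$ and $\Lambda_j=\{\si_{j+1}\le|k|<\si_j\}$. Write $\F=\F_j\otimes\F_<$, where $\F_j$ is the Fock space over $\{|k|\ge\si_j\}$. Let $P_<$ and $H_<$ be the photon momentum and energy on $\F_<$. A pair of forms $(K,\pi)$, with $\pi$ vector-valued, has \emph{level $j$} if
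\[
K=K^\circ-P_<\cdot\pi^\circ+\tfrac12P_<^2+H_<,\qquad \pi=\pi^\circ-P_<,
\]
where $K^\circ$ and $\pi^\circ$ are forms on $\F_j$. It then also has level $j+1$. The pair $(L,\Gamma_0+\bar Q)$ has level $0$. On $\F_j$ we have $L^\circ\ge\si_j/2M$ on the orthogonal complement of $\Psi_0$.

A pair is \emph{normal of size $\delta$} if there are $e\in\mathbb C$ and $V\in\mathbb C^3$ with
\begin{equation}\label{normal}
\|K-e-L\|_r\le\delta,\qquad \|\pi-V-\Gamma_0\|_r\le\delta r^{-1/2}\qquad\text{for all }r>0 .
\end{equation}
Letting $r\to0$ shows that $\Psi_0$ is a left and right eigenvector of $K$ with eigenvalue $e$, that $V=\ip{\Psi_0}{\pi\Psi_0}$, and that $\Re(K-e)\ge(1-\delta)L$.

\begin{lemma}\label{step}
Let $(K,\pi)$ and $(K',\pi')$ have level $j$, and let $(K,\pi)$ be normal of size $\delta\le1/2$. Suppose that $\|K'-K\|_{\si_j}\le\kappa$ and $\|\pi'-\pi\|_r\le\kappa r^{-1/2}$ for $r\ge\si_j$, where $\kappa$ is sufficiently small. Then there is an invertible operator $U$ on $\F_j$ such that $(U^{-1}K'U,U^{-1}\pi'U)$ is normal of size $\delta+C\kappa$, with
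\[
|e'-e|\le C\kappa\si_j,\qquad|V'-V|\le C\kappa\si_j^{1/2}.
\]
The operators $U^{\pm1}-1$ and their adjoints have norm at most $C\kappa$ on $\F$, for the usual norm and for each $\|\cdot\|_r$ with $r\ge\si_j$. The construction preserves holomorphic dependence on parameters.
\end{lemma}

\begin{proof}
\emph{The new eigenprojection.} We first work on $\F_j$ and write $[\psi]=\si_j^{-1/2}\|\psi\|_{\si_j}$. For $|z|=\si_j/8M$, the form $K^\circ-e-z$ is block diagonal with respect to $\Pi=|\Psi_0\rangle\langle\Psi_0|$. Its real part is at least $L^\circ/4$ on $\Psi_0^\perp$. By the Lax--Milgram lemma it has a uniformly bounded inverse from the dual of $\|\cdot\|_{\si_j}$ to $\|\cdot\|_{\si_j}$. A Neumann series now shows that the Riesz projection $\Pi'$ of $K'^\circ-e$ for this circle has rank one. Its eigenvalue $e'-e$ is $O(\kappa\si_j)$, and $\Pi'=|\psi_1\rangle\langle\psi_2|$ with $[\psi_i-\Psi_0]\le C\kappa$. Set
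\[
U=1+(\Pi'-\Pi)(2\Pi-1),\qquad\text{so that }U\Pi=\Pi'U .
\]

\emph{Bounds on $U$.} It suffices to show that $|\psi_3\rangle\langle\psi_4|\otimes1$ has norm at most $C[\psi_3][\psi_4]$ for $\|\cdot\|_r$, $r\ge\si_j$. We may fix the values $P$ and $s\ge|P|$ of $P_<$ and $H_<$. By \eqref{L1} and \eqref{L2} we then have $s/M\le L\le C(L^\circ+P^2+s)$. So we need
\[
(r+s+P^2)\,|\ip{\psi_4}\psi|^2\le C[\psi_4]^2\|\psi\|_r^2 .
\]
This is clear except for the term $P^2$ when $|P|>1$. In that case $\|\psi\|_1\le C\|\psi\|_r$, and we use $P\ip{\psi_4}\psi=\ip{\Gamma_0^\circ\psi_4}\psi-\ip{\psi_4}{\Gamma_0\psi}$ together with $\Gamma_0^2\le C(L+1)$. The bound in the usual norm is the limit $r\to\infty$.

\emph{Normality.} Put $V'=\ip{\Psi_0}{U^{-1}\pi'U\Psi_0}$ and
\[
\Delta=U^{-1}(K'-e')U-(K-e),\qquad \Delta_1=U^{-1}(\pi'-V')U-(\pi-V).
\]
The bounds on $U$ give the estimate on $V'-V$. They also give $\|\Delta\|_r\le C\kappa$ and $\|\Delta_1\|_r\le C\kappa r^{-1/2}$ for $r\ge\si_j$. It remains to prove these two bounds for $r<\si_j$.

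Where $s\ge\si_j$, the norms $\|\cdot\|_r$ and $\|\cdot\|_{\si_j}$ are equivalent by \eqref{L1}. Where $s<\si_j$, \eqref{L2} gives $L\ge c(L^\circ+s)$, and
\[
\Delta_1=\Delta_1^\circ,\qquad \Delta=\Delta^\circ-P\cdot(\Delta_1^\circ+V'-V).
\]
By construction $\Pi\Delta^\circ=\Delta^\circ\Pi=0$ and $\Pi\Delta_1^\circ\Pi=0$. On $\F_j$ the gap gives $\|(1-\Pi)\psi\|_{\si_j}\le C\|\psi\|_r$, while $\|\Pi\psi\|_{\si_j}\le(\si_j/r)^{1/2}\|\psi\|_r$. Hence the two bounds hold for $\Delta^\circ$ and $\Delta_1^\circ$ and all $r>0$. Taking $r=P^2\le s$ in the second shows that $P\cdot\Delta_1^\circ$ is form bounded by $C\kappa(L^\circ+s)$. Finally, $|P||V'-V|\le C\kappa s$.
\end{proof}

\begin{lemma}\label{shell}
Let $F$ be supported in $\Lambda_j$. Let $B$ be a form which commutes with $\dG(\one_{\Lambda_j})$ and satisfies $\|B\|_r\le r^{-1/2}$ for $r\ge\si_j$. Then
\[
\|a^{(*)}(F)\psi\|\le C\si_j^{-1/2}\|F\|_2\|\psi\|_{\si_j},\qquad \|Ba^{(*)}(F)\|_{\si_j}+\|a^{(*)}(F)B\|_{\si_j}\le C\si_j^{-1/2}\|F\|_2 .
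\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{L1}. Let $\psi_n$ be the component of $\psi$ with $n$ photons in $\Lambda_j$, and let $r=(n+1)\si_j$. By \eqref{L1}, the norms $\|\cdot\|_r$ and $\|\cdot\|_{\si_j}$ are equivalent on the sectors $n$ and $n\pm1$. Adding a photon $k\in\Lambda_j$ changes $L$ into $L(k)$. So \eqref{L2} gives $\|a^{(*)}(F)\psi_n\|_r\le C\sqrt{n+1}\,\|F\|_2\|\psi_n\|_r$. The factor $\sqrt{n+1}$ is cancelled by $\|B\|_r$. We sum over $n$ using the Cauchy--Schwarz inequality. The other ordering follows by taking adjoints.
\end{proof}

Let $S_0$ be the open, $O(3)$-invariant set of points near which statements (a), (b) and (c) of Proposition~\ref{spec} hold, apart from the condition on the rank. Put $m_\si(Q)=\int_{\om<\si}kf_Q^2\,d^3k$. This function and its derivatives are $O(\si^\nu)$.

\begin{lemma}\label{nf}
There is $\si_M>0$, independent of $|\lambda|\le M$, with the following property. If $\si\le\si_M$ and $\bar p$ is $(M,\si)$-good and satisfies \eqref{g3}, then $\bar p+m_\si(\bar Q)\in S_0$.
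\end{lemma}

\begin{proof}
\emph{Step 1: the induction.} Let $\vp_z(F)=\int F(k)(e^{iz}a^*(k)+e^{-iz}a(k))\,d^3k$. The parameter $z$ will control the photon number. For complex $(p',z,Q)$ near $(\bar p,0,\bar Q)$ define $A_j=\vp_z(kf_Q\one_{\Lambda_j})$ and
\[
\pi_j=p'-\Pf+\sum_{i<j}A_i,\qquad K_j=\tfrac12\pi_j^2+\Hf+\vp_z(v_\si)-Q\cdot\sum_{i<j}A_i .
\]
This pair has level $j$, and
\begin{equation}\label{incr}
K_{j+1}-K_j=\tfrac12\big((\pi_j-Q)\cdot A_j+A_j\cdot(\pi_j-Q)+A_j^2\big).
\end{equation}
We restrict the parameters to $|p'-\bar p|<\kappa\sqrt\si$ and $|z|<\kappa\si$, with a small constant $\kappa$. With $\xi=p'-\bar p$ we have
\[
K_0=L+\xi\cdot\Gamma_0+\vp_z(v_\si)-\vp(v_\si)+\text{const},\qquad \pi_0=\Gamma_0+\bar Q+\xi .
\]
By \eqref{L2} and Lemma~\ref{step}, an operator $U_0$ makes this pair normal of size $C\kappa\le1/4$. Its vector $V_0=:Q_0(p',z)$ does not depend on $Q$, and $|Q_0-\bar Q|\le C\sqrt\si$.

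We construct holomorphic functions $Q_j(p',z)$ and, on the domain $|Q-Q_j|<\sqrt{\si_j}$, holomorphic operators $\U_j=U_0\cdots U_j$ on $\F_j$. They will satisfy, with $\delta_j=C\sum_{i<j}\si_i^{\nu/2}$:
\begin{itemize}
\item the pair $\U_j^{-1}(K_j,\pi_j)\U_j$ is normal of size $1/4+\delta_j$;
\item its vector $V_j$ satisfies $V_j(Q_j)=Q_j$ and $\|\pa_QV_j\|\le\delta_j$.
\end{itemize}
For small $\si$ we have $\delta_j\le1/4$.

Assume these properties for $j$. Then $|V_j-Q|\le2\sqrt{\si_j}$. So $B_j=\U_j^{-1}\pi_j\U_j-Q$ satisfies $\|B_j\|_r\le Cr^{-1/2}$ for $r\ge\si_j$. The operator $\U_j$ commutes with $A_j$, and $\si_j^{-1/2}\|kf_Q\one_{\Lambda_j}\|_2\le C\si_j^{\nu/2}$. By \eqref{incr} and Lemma~\ref{shell}, we can apply Lemma~\ref{step} at level $j+1$, with $C\si_j^{\nu/2}$ in place of $\kappa$. It provides $U_{j+1}$, and
\[
|V_{j+1}-V_j|\le C\si_j^{\nu/2}\sqrt{\si_j}.
\]
Cauchy's estimate gives the bound on $\pa_QV_{j+1}$ for $|Q-Q_j|\le0.9\sqrt{\si_j}$. So $V_{j+1}$ is a contraction of the ball $|Q-Q_j|\le0.1\sqrt{\si_j}$ into itself. Let $Q_{j+1}$ be its fixed point. The new domain lies in $|Q-Q_j|\le0.9\sqrt{\si_j}$, which closes the induction.

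From now on $Q=\lim Q_j(p',z)$. This point belongs to all the domains. The sequences $\U_j^{\pm1}$, $K_j$, $\pi_j$ and $e_j$ converge uniformly, in the norms associated with $\|\cdot\|_1$, and $\U_j^{\pm1}$ also converge in the usual operator norm. Call the holomorphic limits $\U^{\pm1}$, $K$, $\pi$ and $e$. The pair $\U^{-1}(K,\pi)\U$ satisfies \eqref{normal} with $\delta=1/2$ and $V=Q$.

\emph{Step 2: real parameters.} For real parameters $K_j$ is self-adjoint. By normality $e_j$ is its simple lowest eigenvalue, and $V_j$ is the ground state expectation of $\pi_j$. The same holds in the limit. A real $z$ acts by conjugation with $e^{izN}$. Hence $V_j$ and $Q_j$ are real for real parameters, and $e_j$, $V_j$, $Q_j$ do not depend on $z$.

Set $p=p'+m_\si(Q(p'))$. This map differs from the translation by $m_\si(\bar Q)$ by $O(\si^{\nu+1/2})$, on a complex ball of radius $\kappa\sqrt\si$. For small $\si$ it therefore has a holomorphic inverse near $\bar p+m_\si(\bar Q)$, which is real on real points. With $f_>=f_Q\one_{\om\ge\si}$ and $z=0$, comparison with \eqref{Hw} gives
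\[
W(f_>)^*\Hw_{p,Q}W(f_>)=K+\int_{\om<\si}(\om f_Q^2-2vf_Q)\,d^3k .
\]
The spectrum of $\Hw_{p,Q}$ begins at $E_p$. Indeed, the conjugates of $H_p$ by $W(f_Q\one_{\om\ge\tau})$ converge to it as $\tau\to0$, with form errors $o(1)(1+\Hf+\Pf^2)$. Thus $E_p$ is a simple eigenvalue of $\Hw_{p,Q}$ and is analytic in $p$. The ground state expectation of $\pi$ is $Q$, so $E_{p+\xi}\le E_p+Q\cdot\xi+\xi^2/2$. It follows that $Q=\nabla E_p$, and $|Q|<1$.

A simple eigenvector is also an eigenvector of $e^{is\dG(\one_\Delta)}$ for all $s$ and all $\Delta\subset\{v=0\}$. It therefore has no photons in $\{v=0\}$. By Lemma~\ref{PF} it is not orthogonal to $\Omega$.

\emph{Step 3: the perturbed resolvent.} Constants may now depend on $\si$. After conjugation by $W(f_>)$, the difference $\Hw_p[g]-\Hw_p$ is the value at $z=0$ of
\begin{gather*}
\mathcal P=\tfrac12\big(Z^2-(\pi-Q)\cdot Z-Z\cdot(\pi-Q)\big),\\
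Z=e^{iz}a^*(g)+e^{-iz}a(g)+2\int f_>\Re g\,d^3k .
\end{gather*}
We split $g$ into the pieces $g\one_{\Lambda_j}$ and $g\one_{\om\ge\si}$.

For $g\one_{\Lambda_j}$ write $\U=\U_j\U'$. The operators $\U'^{\pm1}$ and their adjoints are uniformly bounded for $\|\cdot\|_{\si_j}$. The operator $\U_j$ commutes with the fields in $\Lambda_j$, and $\U_j^{-1}(\pi-Q)\U_j=B_j+\sum_{i\ge j}A_i$. By Lemma~\ref{shell}, this piece contributes at most $C\si_j^{-1/2}\|g\one_{\Lambda_j}\|_2$ to the $\|\cdot\|_{\si_j}$-norm of the part of $\U^{-1}\mathcal P\U$ which is linear in $g$. The same quantity bounds its contribution to $\|Z\U\psi\|/\|\psi\|_{\si_j}$ and to $\|Z^*(\U^{-1})^*\psi\|/\|\psi\|_{\si_j}$.

The piece $g\one_{\om\ge\si}$ obeys the corresponding bounds for $\|\cdot\|_1$, with $C\|g\one_{\om\ge\si}\|_2$ on the right. Since $\|\psi\|_s^2\le(1+s/r)\|\psi\|_r^2$, summation shows that the linear and quadratic parts of $\U^{-1}\mathcal P\U$ have $\|\cdot\|_r$-norms at most $C|g|_r$ and $C|g|_r^2$.

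By \eqref{normal}, for $|g|_r\le c$ the form $\U^{-1}(K+\mathcal P-e+r)\U$ differs from $L+r$ by at most $3/4$ in $\|\cdot\|_r$. So
\[
R=r(K+\mathcal P-e+r)^{-1}
\]
exists and is holomorphic in $(p',z)$. It is uniformly bounded, and by the resolvent identity so is each $(r\pa_r)^iD_g^lR$.

\emph{Step 4: photon number.} Choose a vector $\psi$ with finitely many photons such that $\tilde\phi(p',z)=\U|\Psi_0\rangle\langle\Psi_0|\U^{-1}e^{izN}\psi$ is non-zero at the base point. For real parameters, both $\tilde\phi$ and $R\tilde\phi$ are obtained from their values at $z=0$ by applying $e^{izN}$. Both are bounded and holomorphic in $(p',z)$. Cauchy's estimates therefore bound $N^n\pa_{p'}^\alpha\tilde\phi$ and $N^n\pa_{p'}^\alpha(r\pa_r)^iD_g^lR\tilde\phi$ at $z=0$, uniformly in $r$ and $g$. The vectors $\phi_p$ and $\phi(p,r,g)$ arise from $\tilde\phi$ and $R\tilde\phi$ by applying $W(f_>)$ and a smooth normalizing factor. Since $W(f_>)$ acts on $\F^\infty$ smoothly in $p$, this proves (b) and (c) near the base point.
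\end{proof}

\begin{proof}[Proof of Proposition~\ref{spec}]
Fix $R$ and write $E_\si(p)=e_\si(|p|)$. For small $\si$, Lemma~\ref{lip} gives $|e_\si'|\le1$ on $[0,R+2]$. Since $e_\si'(s)-s$ is non-increasing, $e_\si'$ has total variation at most $C_R$ there. We apply the weak type maximal inequality to the measure $|de_\si'|$. It shows that, outside a set of $s$ of measure at most $C_R/M$, the derivative $e_\si'(s)$ exists and
\[
|e_\si'(s')-e_\si'(s)|\le M|s'-s|
\]
at all points of differentiability $s'\le R+2$. Let $X$ be the set of $\bar p$ with $1/M\le|\bar p|\le R$ for which $s=|\bar p|$ has this property.

On $X$ inequality \eqref{g1} holds, because $0\le|\bar p+\xi|-|\bar p|-\xi\cdot\bar p/|\bar p|\le M\xi^2/2$. For large $M$, \eqref{g2} holds by Lemma~\ref{lip}. Moreover $\nabla E_\si$ is $CM$-Lipschitz on $X$. By Lemmas~\ref{gap} and~\ref{nf}, for small $\si$ the map
\begin{equation}\label{map}
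\bar p\mapsto\bar p+m_\si(\nabla E_\si(\bar p))
\end{equation}
sends $X$ into $S_0$. It moves points by $O(\si^\nu)$ and changes distances by a factor $1+O(\si^\nu)$. Let first $\si\to0$ and then $M\to\infty$. We find that $S_0$ has full measure in the ball of radius $R$, and $R$ is arbitrary.

Let $S$ be the subset of $S_0$ on which the Hessian of $E$ has locally constant rank. By analyticity $S_0\setminus S$ is a null set. This proves (a), (b) and (c).

For (d), fix $M=8$ and $\si\le\si_8$. At $\lambda=0$ and $|p|\le3/4$ we have $H_{p,\si}-p^2/2\ge\Hf/4$. For small $|\lambda|$, regular perturbation theory gives \eqref{g3} and shows that $E_\si$ is $C^2$-close to $p^2/2$ on this ball. For $|\bar p|\le1/2$ this yields \eqref{g1}, and also \eqref{g2} for $|\xi|\le1/8$. For larger $\xi$ we use that, for $|p|\le5/8$,
\[
H_{p+\xi,\si}\ge\tfrac12p^2+p\cdot\xi+\tfrac38\Hf+\vp(v_\si)\ge E_\si(p)-\tfrac58|\xi|-C\lambda^2 .
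\]
So Lemma~\ref{nf} applies to all $|\bar p|\le1/2$. The map \eqref{map} is now continuous, radial and close to the identity, so its image contains the ball $|p|<1/3$. For $\mu=0$ and small $|\lambda|$ the Hessian of $E$ is strictly positive on that ball (\cite{AH12}, see \cite[Lemma 2.1]{BDG}). Hence the ball lies in $S$.
\end{proof}

\section{Proof of Lemma~\ref{sp}}\label{appC}

We take $\B$ so small that, in the case of rank $3$, $|q_t(p)-q_t(p')|\ge ct|p-p'|$ on $\B$ for large $t$. This is possible since $q_t/t\to\nabla E$ in $C^1(\B)$. Put $\ell=t^{1/2+\delta}$.

(a) Consider first $\tilde w=(1-\zeta(|y|/\ell))w$. On its support $|y|\ge\ell/3$, so (T2) gives $|Y|\ge|y|/2$ for large $t$. By \eqref{dT} and integration by parts,
\[
I_T[\tilde w]=I_T\Big[\,i\sum_l\big(\pa_{p_l}+a^*(\pa_{p_l}F)-a(\pa_{p_l}F)\big)\frac{Y_l}{|Y|^2}\,\tilde w\Big].
\]
We iterate this identity. A derivative at fixed $x$ acting on $\tilde w$ costs at most $Ct^{1/2}$, by \eqref{amp}. By (T1), a field operator costs $C(t+|y|)^{\mu+\eps}$, and a derivative of $Y/|Y|^2$ costs $C(t+|y|)^{1+\eps}/|y|$. Since $t+|y|\le C|y|^{2/(1+2\delta)}$, each cost is at most $C|y|^{1-\delta}$. Every iteration therefore gains a factor $|y|^{-\delta}$. After enough iterations the integrand is bounded by any prescribed inverse power of $|y|$. Hence $\|I_T[\tilde w]\|_\hil=O(t^{-n})$.

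Next consider the region $|y|\le\ell$, $|y_0|\ge t^\delta/3$, which is empty in rank $3$. Along a leaf, $y$, $y_0$ and $F$ are constant. By (T3) the phase is $p_t\cdot y_0$ or $p\cdot y_0$, up to a constant. Its gradient along the leaf has length at least $|y_0|/2$, and its higher derivatives are $O(|y_0|)$. By \eqref{amp}, derivatives of $w$ along the leaf cost nothing. So each integration by parts gains $t^{-\delta}$. Only $|x|\le Ct$ contributes, so this region also gives $O(t^{-n})$.

It remains to bound $\int_\B\zeta_\delta\,d^3p$.
\begin{itemize}
\item In rank $3$ it is at most $C(\ell/t)^3$ and is supported in $|x|\le t$.
\item In rank $2$ it is at most $C(\ell/t)^2$. Since $q_t=te'p/|p|$, it is supported in the shell $\bigl||x|-t|e'|\bigr|\le C(t^\delta+\ell^2/t)$, whose volume is at most $Ct^{2+2\delta}$.
\item In rank $0$ it is bounded and supported in $|x|\le t^\delta$.
\end{itemize}
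In each case the $L^2$-norm is at most $Ct^{3\delta}$. As $\delta$ is arbitrary, the bound on $I_T[w]$ follows.

(b) The map $q_t:\B\to q_t(\B)$ has a right inverse with Lipschitz constant $C/t$: take the point of the leaf nearest to the centre of $\B$. Extend it to a Lipschitz map on $\R^3$, and compose with the nearest point projection onto $\B$. This defines $p_x$.

Let $(x,p)$ be in the support of $\zeta_\delta$. Then $p_x$ lies within $C\ell/t$ of the point $p_{q_t(p)}$, which is on the leaf through $p$. We join $p$ to $p_x$ by moving first along this leaf and then along a segment. On the leaf, $e^{-i\Theta_0}T$ changes only through the phase $(p_t-p)\cdot y_0=O(t^{-\nu+2\delta})$. On the segment $|y|\le C\ell$. So by \eqref{dT}, (T1) and (T2), the derivative of $e^{-i\Theta_0}T$, applied to the fixed vector $\phi_p$, is $O(t^{1/2-\eta+2\delta})$. Altogether
\[
\big\|\big(T(t,x,p)-\hat T(x)e^{i\Theta_0(t,x,p)}\big)\phi_p\big\|\le Ct^{-\eta+3\delta}.
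\]
On the same set, $|\varrho(p_x)-\varrho(p)|\le Ct^{-1/2+\delta}$ and $|x/t-\nabla E_p|\le C(t^{-1/2+\delta}+t^{-\nu+\delta})$. Both claims now follow from part (a), applied to $T$ and to $e^{i\Theta_0}$ with $6\delta<\eta$. \qed

\end{document}
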